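\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PN}{\mathbb{P}_{N,\beta}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\mob}{\mathsf{a}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Fluct}{\mathrm{Fluct}}
\newcommand{\Mean}{\mathrm{Mean}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Ani}{\mathsf{A}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\dv}{\mathrm{div}\,}
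\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \textit{#2.}}

\begin{document}
\title[Strong approximation of Coulomb gases]{Strong approximation of two-dimensional Coulomb gases by the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At every positive temperature, we couple the two-dimensional Coulomb gas with a Gaussian free field so that the two agree in the bulk at all scales at once. For a smooth test function living on a disc that holds $n$ particles, the linear statistic and its Gaussian counterpart differ by $O(n^{-1/20})$, with stretched exponential tails. The potential generated by the gas is then a log-correlated Gaussian field up to an error which is of order one at each point, and which is uniformly small after mollification at a polylogarithmic number of interparticle distances.

We apply this to the question of Lebl\'e and Serfaty on the regularity needed for the central limit theorem. At every temperature, the theorem holds for all functions of finite Dirichlet energy that have two derivatives in $L^1$ in the Besov sense. It also holds for every function of finite Dirichlet energy, outside a set of positions, orientations and sizes of vanishing measure.

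The free field is built from the noise of a Langevin dynamics. The anisotropy term in the drift is controlled by discontinuous area-preserving changes of variables, which replace the comparison of partition functions.
\end{abstract}
\maketitle

\noindent{\bf keywords:} Coulomb gas, $\beta$-ensembles, Gaussian free field, strong approximation, linear statistics, Langevin dynamics.

\section{Introduction}
\subsection{Presentation of the problem}
Fix $\beta>0$ and a confining potential $V$. The two-dimensional Coulomb gas is the probability measure on $(\R^2)^N$ given by
\begin{equation}\label{gibbs}
d\PN=\frac1{Z_{N,\beta}}\exp\Big(-\frac\beta2\Big(\sum_{i\ne j}-\log|x_i-x_j|+N\sum_{i=1}^NV(x_i)\Big)\Big)\,dx_1\cdots dx_N .
\end{equation}
Its empirical measure converges to the equilibrium measure $\mu_V$, which has density $\Delta V/4\pi$ on a compact set $\Sigma$. The fluctuation of a test function $\xi$ is
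$$\Fluct_N(\xi):=\sum_{i=1}^N\xi(x_i)-N\int\xi\,d\mu_V .$$
Lebl\'e and Serfaty \cite{LS}, and independently Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}, proved that for smooth $\xi$ supported in the interior of $\Sigma$ this variable is asymptotically Gaussian, with
\begin{equation}\label{meanvar}
\Mean(\xi):=\frac1{2\pi}\Big(\frac1\beta-\frac14\Big)\int\xi\,\Delta\log\Delta V,\qquad \Var(\xi):=\frac1{2\pi\beta}\int|\nabla\xi|^2 .
\end{equation}
In other words, the potential of the gas converges to a Gaussian free field (GFF) in the sense of finite-dimensional distributions.

This describes a bounded number of observables, whereas the potential fluctuates on about $\log N$ scales and at about $N$ locations. It also leaves open the first question raised in \cite{LS}: how regular must $\xi$ be? Our purpose is to compare the whole field with a GFF on one probability space, as Koml\'os, Major and Tusn\'ady \cite{KMT} did for random walks and Brownian motion, and to deduce central limit theorems for rough test functions.

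\subsection{Notation}
We identify $\R^2$ with $\C$ and write $\g(x):=-\log|x|$. We fix a smooth radial probability density $\eta$ supported in the unit disc $B(0,1)$, and set $\eta_r:=r^{-2}\eta(\cdot/r)$. For a random variable, $\|\cdot\|_p$ is the $L^p$ norm.

A \emph{bump of scale $r$} is a smooth function $\xi$ supported in a disc of radius $r$, such that $|\partial^\alpha\xi|\le r^{-|\alpha|}$ for $|\alpha|\le12$.

A compact subset $K$ of the interior of $\Sigma$ is fixed throughout. We write $A\lesssim B$ for $A\le CB$, where $C$ depends only on $\beta,V,K$ unless stated otherwise. By \emph{GFF} we mean a centered Gaussian process $G$, indexed linearly by the $H^1$ functions supported in $K$, such that $\E\,G(\xi)^2=\Var(\xi)$. Thus $G(\xi)$ is a multiple of the Dirichlet pairing of $\xi$ with a free field in any domain containing $K$.

\subsection{Assumptions}
Let $\zeta_V:=\g*\mu_V+V/2-c_V$, with the constant $c_V$ chosen so that $\zeta_V\ge0$ everywhere and $\zeta_V=0$ on $\Sigma$.
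\begin{description}
\item[(H1) - Regularity and growth] $V\in C^\infty(\R^2)$ and $\liminf_{|x|\to\infty}V(x)/(2\log|x|)>1$.
\item[(H2) - Non-degeneracy] $\partial\Sigma$ is of class $C^1$, $\Delta V>0$ in a neighborhood of $\Sigma$, and $\zeta_V\ge c\min(\dist(\cdot,\Sigma)^2,1)$ for some $c>0$.
\end{description}
These are the hypotheses of \cite{Ser}, except that we do not count the derivatives of $V$. They hold for $V(x)=|x|^2$. There is no restriction on $\beta$.

\subsection{The strong approximation theorem}
\begin{theo}[Coupling at all scales]\label{th1}
Assume (H1) and (H2). There is $C=C(\beta,V,K)$ such that, for every $N\ge C$, one can define on the same probability space a configuration with law $\PN$ and a GFF $G$ with the following property. Set
$$\Err_N(\xi):=\Fluct_N(\xi)-\Mean(\xi)-G(\xi).$$
For every $\ell\in[N^{-1/2},1]$, every bump $\xi$ of scale $\ell$ supported in $K$, and every $p\ge1$,
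\begin{equation}\label{main}
\|\Err_N(\xi)\|_p\le Cp^2(\ell\sqrt N)^{-1/10}.
\end{equation}
\end{theo}
The coupling does not depend on $\xi$. By \eqref{main}, the probability that $|\Err_N(\xi)|$ exceeds $u(\ell\sqrt N)^{-1/10}$ is at most $Ce^{-\sqrt u/C}$. For $\ell=N^{-1/2}$ no coupling can have a vanishing error: if $\xi\ge0$, then $\Fluct_N(\xi)$ is bounded below by a constant, whereas $G(\xi)$ is not.

To express this in terms of the potential, fix $\ell_0\in(0,1)$ and a compact set $K'$ whose $4\ell_0$-neighborhood lies in $K$. For $0\le\ell\le\ell_0$, with the convention $\g*\eta_0=\g$, let
$$\xi_{x,\ell}:=(\g*\eta_\ell-\g*\eta_{\ell_0})(\cdot-x),\qquad h_{N,\ell}(x):=\Fluct_N(\xi_{x,\ell}),\qquad G_\ell(x):=G(\xi_{x,\ell}).$$
So $h_{N,0}$ is the potential of the gas, which is minus the centered logarithm of the modulus of its characteristic polynomial, with its average at the fixed scale $\ell_0$ removed. The Gaussian field $G_\ell$ is log-correlated, with variance $\beta^{-1}\log(1/\ell)+O(1)$.

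\begin{coro}[The potential]\label{pot}
Under the coupling of Theorem \ref{th1}, for $p\ge1$ and $N^{-1/2}\le\ell\le\ell_0$,
\begin{align}
\sup_{x\in K'}\|h_{N,0}(x)-G_{N^{-1/2}}(x)\|_p&\le Cp^2,\label{pot1}\\
\E\sup_{x\in K'}\big|h_{N,\ell}(x)-\Mean(\xi_{x,\ell})-G_\ell(x)\big|&\le C(\log N)^2(\ell\sqrt N)^{-1/10},\label{pot2}
\end{align}
where $C$ also depends on $\ell_0$.
\end{coro}
Hence, for $\ell\ge N^{-1/2}(\log N)^{21}$, the mollified potential is within $o(1)$ of a Gaussian field in the uniform norm. Results on the extremes or the exponential of that field carry over to it.

\subsection{Additional results: rough test functions}
Let $\Delta_h\xi:=\xi(\cdot+h)-\xi$. A compactly supported $\xi\in L^1$ belongs to the Besov space $B^2_{1,\infty}$ if
\begin{equation}\label{besov}
\sup_{h\neq0}|h|^{-2}\|\Delta_h^3\xi\|_{L^1}<\infty .
\end{equation}

\begin{theo}[Two derivatives in $L^1$]\label{th2}
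Let $\xi\in H^1\cap B^2_{1,\infty}$ be supported in the interior of $K$. Then $\E|\Err_N(\xi)|\to0$. In particular $\Fluct_N(\xi)$ converges in law to a Gaussian variable with mean and variance \eqref{meanvar}.
\end{theo}
This class contains $H^2$, $W^{2,1}$ and the continuous piecewise smooth functions. Since $\|\Delta_h^3\g\|_{L^1}=C|h|^2$, it also contains every $\xi\in H^1$ whose Laplacian is a finite measure. So $h_{N,0}$ may be tested against any measure of finite logarithmic energy on $K'$, for instance on a circle or on a Cantor set.

Finite Dirichlet energy alone is enough, provided that the test function is in general position.

\begin{theo}[Finite Dirichlet energy]\label{th3}
Let $\xi\in H^1$ have compact support. Let $\mathcal S$ be a compact set of similarities $\gamma(z)=b+qz$, with $(b,q)\in\C\times\C^*$, which all send $\supp\xi$ into the interior of $K$. Then
$$\lim_{N\to\infty}\int_{\mathcal S}\E\,|\Err_N(\xi\circ\gamma^{-1})|^2\,db\,dq=0 .$$
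Thus the central limit theorem holds for $\xi\circ\gamma^{-1}$, uniformly in $\gamma$ outside a subset of $\mathcal S$ whose measure tends to zero.
\end{theo}
The space $H^1$ is the largest one on which the variance \eqref{meanvar} is finite. The exponent $2$ of Theorem \ref{th2} cannot be lowered at zero temperature, for an elementary reason.

\begin{prop}\label{zero}
Let $0<s<2$, assume that $K$ has nonempty interior, and fix one configuration of $N$ points for each $N$, for instance an energy minimizer. Then $\sup_N|\Fluct_N(\xi)|=\infty$ for some $\xi\in C^s$ supported in $K$.
\end{prop}

\subsection{Motivation and existing literature}
For $\beta=2$ the gas is determinantal. Its convergence to the GFF is due to Rider and Vir\'ag \cite{RV1} for the Ginibre ensemble and $C^1$ test functions, and to Ameur, Hedenmalm and Makarov \cite{AHM} for more general $V$. For invariant determinantal models the class $H^1$ is reached in \cite{RV2}; see \cite{CGX} for recent results on singular statistics of the spherical ensemble.

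For general $\beta$, the interior theorem of \cite{LS} requires $\xi\in C^{2,1}$, and that of \cite{BBNY} requires $\xi\in C^4$. Armstrong and Serfaty \cite{AS} proved local laws down to the microscopic scale. Serfaty \cite{Ser} deduced from them uniform bounds on fluctuations and a quantitative central limit theorem at every scale $\ell\gg N^{-1/2}$. The leading order of the maximum of the potential is found in \cite{LLZ}. Boursier and Lebl\'e \cite{BL} recently established the existence of a fluid phase.

These works concern laws. We know of no earlier coupling of the gas with a GFF at all scales, and of no central limit theorem at general $\beta$ below the regularity $C^{2,1}$. On the real line, a strong approximation for the Gaussian $\beta$-ensemble was obtained by Lambert and Paquette \cite{LP} from its tridiagonal model.

\subsection{Open questions}
Our results are confined to the interior of $\Sigma$, so they do not contain the boundary case of \cite{LS}. The exponent $1/10$ is not optimal.

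We neither prove nor disprove that the exceptional set in Theorem \ref{th3} is empty. The following heuristic, which is not used below, suggests that this depends on the phase. At large $\beta$ one expects a solid whose translational correlations decay like $r^{-\sigma}$, with $\sigma\to0$ as $\beta\to\infty$ \cite{NH}. A test function of amplitude $N^{-s/2}$ that oscillates with the lattice would then have fluctuations of size $N^{1-s/2-\sigma/4}$. The central limit theorem would fail in $C^s$ for $s<2-\sigma/2$, and so in $C^1$ and in $H^1$. We therefore expect $2$ to be the best exponent valid at all temperatures.

\subsection{Outline of the proof and the paper}
Section \ref{s2} recalls the two a priori estimates that we import and turns them into bounds on bilinear statistics.

Consider the Langevin dynamics whose mobility is the inverse of the equilibrium density. Every smooth linear statistic relaxes at the same rate:
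$$d\,\Fluct_N(\xi)=-\big(\Fluct_N(\xi)-\Mean(\xi)\big)\,d\tau+\text{error}+\text{noise}.$$
This is the loop equation of \cite{AHM,BBNY}, and it is derived in Section \ref{s4}. The idea of reading it as an approximate eigenvector equation for a generator was used on the line by Lambert, Ledoux and Webb \cite{LLW}.

The main error term is the anisotropy of \cite{LS}, that is, the traceless part of the stress. In \cite{LS,BBNY,Ser} it is shown to be small by means of an expansion of the free energy. Section \ref{s3} gives a direct argument. We cut out a nearly circular ellipse and give it a quarter turn inside itself. This preserves Lebesgue measure, strains the interior slightly, and costs only a surface energy. If the stress were anisotropic, such a \emph{slip} would lower the energy by a large amount, which is exponentially unlikely. The underlying physical principle is that a system at equilibrium cannot sustain a shear stress \cite{SBK}. To control the cut we average over its position, orientation and size, in the spirit of Graf and Schenker \cite{GS}.

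In Section \ref{s5} we allocate a cell of the background to each particle, by a dyadic matching in the spirit of \cite{AKT}. The Brownian motions of the particles are then the integrals of a single white noise over these cells. The Ornstein--Uhlenbeck process driven by this white noise is the GFF of Theorem \ref{th1}.

Section \ref{s6} proves the other results. Theorem \ref{th2} also needs the decay of density correlations at every temperature. We obtain it from localized translations, a method of Fr\"ohlich and Pfister \cite{FP} that was adapted to the Coulomb gas by Lebl\'e \cite{Leb}.

\section{Preliminaries}\label{s2}
\subsection{Blown-up variables}
Until the end of Section \ref{s5} we multiply all lengths by $L:=\sqrt N$. The quantities $\Mean$ and $\Var$ keep their form under this scaling, with $\log\Delta V$ replaced by $\log\mu$ below. Set
$$\mu(x):=\mu_V(x/L),\qquad X:=\sum_i\delta_{x_i},\qquad f:=X-\mu,\qquad f(\varphi):=\int\varphi\,df .$$
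For a kernel $k$ we write
$$[k]:=\iint_{x\ne y}k(x,y)\,f(dx)f(dy).$$
By the splitting formula \cite[Section 2.1]{LS}, the points have a density proportional to $e^{-\beta H}$, where
\begin{equation}\label{H}
H:=\tfrac12[\g(x-y)]+N\sum_i\zeta_V(x_i/L).
\end{equation}
The \emph{bulk} $\B$ is the blow-up of the set of points at distance at most $\frac12\dist(K,\partial\Sigma)$ from $K$. In $\B$ the last term of \eqref{H} vanishes, $\mu$ is bounded above and below, and $|\partial^\alpha\mu|\lesssim_\alpha L^{-|\alpha|}$.

The letter $x_0$ always denotes a point of $LK$. All radii lie between $1$ and a bounded multiple of $\ep_0L$, where $\ep_0=\ep_0(K,V)\le1$ is so small that every disc appearing below is contained in $\B$. We take $N$ large.

\subsection{A priori estimates}
The following two facts are known.

\begin{prop}\label{input}
\begin{enumerate}
\item If $\varphi$ is supported in a disc of radius $r\ge1$ contained in $\B$, and $|\partial^\alpha\varphi|\le r^{-|\alpha|}$ for $|\alpha|\le3$, then $\E\exp(|f(\varphi)|/C)\le C$.
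\item Let $\tilde f$ be obtained from $f$ by spreading each $\delta_{x_i}$ uniformly on the unit circle centered at $x_i$. Then $\E\exp\big(C^{-1}\int_{\R^2}|\nabla\g*\tilde f|^2\big)\le e^{CN}$.
\end{enumerate}
\end{prop}
Item (1) is \cite[Corollary 2.1]{Ser}. There the statistic is centered with the thermal equilibrium measure. That measure differs from $\mu_V$ by $O(1/N)$ in the bulk \cite[Section 2.1]{Ser}, which changes $f(\varphi)$ by $O(1)$. Item (2) is the global bound on the electric energy, see \cite[Sections 2.2 and 2.8]{LS}.

\begin{lem}\label{lin}
Let $p\ge1$.
\begin{enumerate}
\item[(a)] For $\varphi$ as in Proposition \ref{input}, $\|f(\varphi)\|_p\lesssim p$. Moreover $\|X(B(x,r))\|_p\lesssim pr^2$.
\item[(b)] If $|\partial^\alpha\varphi(y)|\le(1+|y-x_0|)^{-1-|\alpha|}$ for all $y\in\R^2$ and $|\alpha|\le3$, then $\|f(\varphi)\|_p\lesssim p$.
\item[(c)] For a square $Q$ of side $r\ge1$ in the bulk, $\|f(Q)\|_p\lesssim pr$.
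\item[(d)] The density of $\E X$ is bounded on $LK$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) follows from Proposition \ref{input}, after dominating the indicator of the disc by a smooth function.

(b) Cut $\varphi$ along dyadic annuli around $x_0$, up to radius $\ep_0L$. By (a), the piece at scale $r$ contributes $O(p/r)$. The remainder $\varphi_\infty$ satisfies $\|\nabla\varphi_\infty\|_{L^2}\lesssim L^{-1}$ and $\|\nabla\varphi_\infty\|_{L^\infty}\lesssim L^{-2}$. Therefore
$$|f(\varphi_\infty)|\le N\|\nabla\varphi_\infty\|_{L^\infty}+|\tilde f(\varphi_\infty)|\lesssim1+L^{-1}\|\nabla\g*\tilde f\|_{L^2}.$$
By Proposition \ref{input}(2), the $L^p$ norm of $\|\nabla\g*\tilde f\|_{L^2}$ is $O(\sqrt{N+p})$.

(c) The function $\1_Q-\1_Q*\eta$ is bounded and supported in $O(r)$ unit discs. For $1\le2^j\le r$, the function $\1_Q*(\eta_{2^j}-\eta_{2^{j+1}})$ is a sum of $O(r/2^j)$ bumps of scale comparable to $2^j$. The last term of the telescopic sum is a bounded multiple of a bump. Apply (a) to each term.

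(d) With the other points fixed, $x_1\mapsto-\beta H+C|x_1-x|^2$ is subharmonic in $B(x,1)$, and so is its exponential. The mean value inequality bounds $e^{-\beta H}$ at $x_1=x$ by a constant times its integral over $B(x,1)$. Integrating in the other points, the density of $\E X$ at $x$ is $O(\E X(B(x,1)))$. This is a simple case of the argument of \cite{Tho}.
\end{proof}

\subsection{Bilinear statistics}
\begin{lem}\label{bil}
Let $p\ge1$.
\begin{enumerate}
\item[(a)] Let $k$ be supported in $\{x\in B(x_1,r)\}$. Assume that one of the following holds for all $|\alpha|\le6$ and $|\alpha'|\le3$:
\begin{itemize}
\item $k$ is supported in $\{|y-x_1|\le100r\}$ and $|\partial_x^\alpha\partial_y^{\alpha'}k|\le r^{-|\alpha|-|\alpha'|}$;
\item $x_1=x_0$ and $|\partial_x^\alpha\partial_y^{\alpha'}k|\le r^{-|\alpha|}(r+|y-x_0|)^{-1-|\alpha'|}$.
\end{itemize}
Then $\|\iint k\,df\,df\|_p\lesssim p^2$, the diagonal being included in the integral.
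\item[(b)] Let $k$ be supported in $\{x\in B(x_0,R),\ |x-y|\le40R\}$, and assume that
$$|\partial^\alpha k(x,y)|\le(1+|x-y|)\,|x-y|^{-|\alpha|}\qquad\text{for }x\ne y,\ |\alpha|\le9 .$$
Then $\|[k]\|_p\lesssim p^2R^2$. If moreover $k$ vanishes for $|x-y|\le s$, where $s\ge1$, then $\|[k]\|_p\lesssim p^2R^2/s$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Expand $k$ in a Fourier series in $x$, on a square of side $2\pi r$ centered at $x_1$. This gives
$$k(x,y)=\sum_{m\in\mathbb Z^2}\vartheta(x)e^{im\cdot x/r}\varphi_m(y),$$
where $\vartheta$ is a cutoff at scale $r$. The function $(1+|m|)^6\varphi_m$ satisfies, up to a constant, the hypothesis of Lemma \ref{lin}(a) or (b). Also $\|f(\vartheta e^{im\cdot x/r})\|_{2p}\lesssim p(1+|m|)^3$. We conclude by the Cauchy--Schwarz inequality, since $\sum_m(1+|m|)^{-3}<\infty$.

(b) Decompose $k$ smoothly according to the dyadic size $r$ of $|x-y|$. The part where $|x-y|\le2$ is bounded by a sum of $O(R^2)$ terms of the form $C(X+\mu)(B(x,3))^2$, each of norm $O(p^2)$. The part of size $r\ge1$ vanishes on the diagonal. By a partition of unity in $x$, it is a sum of $O(1+R^2/r^2)$ kernels as in (a), each multiplied by $O(r)$. As $r\lesssim R$, it contributes $O(p^2R^2/r)$. Now sum over $r$.
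\end{proof}

\subsection{Area-preserving changes of variables}
For a map $\Phi$ of the plane, $H\circ\Phi$ denotes the energy of the configuration $(\Phi x_1,\dots,\Phi x_N)$, and
$$k_\Phi(x,y):=\g(\Phi x-\Phi y)-\g(x-y).$$

\begin{lem}\label{maps}
Let $\Phi$ be a bijection of $\R^2$ that preserves Lebesgue measure and is the identity outside $B(x_0,\rho)$. Then
\begin{equation}\label{expone}
\E\exp\big(-\beta(H\circ\Phi-H)\big)=1,
\end{equation}
and $H\circ\Phi-H=\frac12[k_\Phi]+\mathcal R_\Phi$, with $\|\mathcal R_\Phi\|_p\lesssim p\rho^5/L$.
\end{lem}
\begin{proof}
The identity \eqref{expone} is a change of variables. The map $\Phi$ leaves the last term of \eqref{H} unchanged, and replaces $f$ by $\Phi_\#f+\delta$, where $\delta:=\mu\circ\Phi^{-1}-\mu$. Hence
$$\mathcal R_\Phi=f\big((\g*\delta)\circ\Phi\big)+\tfrac12\int(\g*\delta)\,\delta .$$
The function $\delta$ is supported in $B(x_0,\rho)$, has integral zero, and satisfies $|\delta|\lesssim\rho/L$. So $|\g*\delta|\lesssim\rho^3/L$ on $B(x_0,3\rho)$, and $|\partial^\alpha\g*\delta(y)|\lesssim(\rho^4/L)|y-x_0|^{-1-|\alpha|}$ outside $B(x_0,2\rho)$. Use the counting bound of Lemma \ref{lin}(a) in the first region, and Lemma \ref{lin}(b) in the second. The deterministic term is $O(\rho^6/L^2)$.
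\end{proof}

\section{Slips and smallness of the anisotropy}\label{s3}
Fix a smooth function $\chi$ equal to $1$ on $[0,20]$ and to $0$ on $[40,\infty)$. Let $e(z):=\bar z/z$. For a weight $w$ and a range $s\ge1$, the \emph{anisotropy} is
$$\Ani_s(w):=\big[w(x)\,e(x-y)\,\chi(|x-y|/s)\big].$$
For a weight at scale $R$, Lemma \ref{bil}(b) bounds it by $R^2$. We gain a power of $R$.

\begin{prop}\label{ani}
If $w$ is supported in $B(x_0,R)\cap LK$ and $|\partial^\alpha w|\le R^{-|\alpha|}$ for $|\alpha|\le10$, then
$$\|\Ani_R(w)\|_p\lesssim p^2R^{2-1/10}.$$
\end{prop}
\begin{proof}
Let $\ell:=R^{1/4}$ and $t:=\ell^{-1/2}\le1$. In Steps 1 to 5 we treat one particular weight at scale $\ell$, centered at an arbitrary point of $LK$, which we take as the origin.

\step1{The model slip} Consider the ellipse and the linear map
$$E:=\{(u,v):e^{-t}u^2+e^tv^2<1\},\qquad \sigma(u,v):=(-e^tv,e^{-t}u).$$
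The map $\sigma$ has determinant $1$ and preserves $E$. Since $\sigma^2=-I$, the matrix $\sigma-I$ has a bounded inverse. Let $\Phi$ be equal to $\sigma$ on $E$ and to the identity elsewhere. We have
\begin{equation}\label{strain}
\g(\sigma z)-\g(z)=-\tfrac12\log\big(\cosh2t-\sinh2t\,\Re e(z)\big)=t\,\Re e(z)+O(t^2).
\end{equation}
Define $k^\flat(x,y):=k_\Phi(x,y)-t\,\1_{|x|<1}\Re e(x-y)$. We claim that for $0<|z|\le40$,
\begin{equation}\label{flat}
\int_{|x|\le50}|k^\flat(x,x-z)|\,dx\lesssim t^2+|z|\log(100/|z|).
\end{equation}
Suppose first that $x$ and $x-z$ are both in $E$, or both outside $E$. By \eqref{strain}, $k^\flat=O(t^2)$, unless $x$ lies in the symmetric difference of $E$ and the unit disc. That set has area $O(t)$, and $k^\flat=O(t)$ on it.

The set of $x$ for which exactly one of the two points is in $E$ has area $O(|z|)$. On this set,
$$|k^\flat|\lesssim1+\big|\log|z|\big|+\big|\log|(\sigma-I)x+c|\big|,$$
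where $c$ takes one of two bounded values that depend on $z$. By rearrangement, the integral of the last logarithm over a bounded set of area $O(|z|)$ is $O(|z|\log(100/|z|))$. This proves \eqref{flat}.

\step2{Averaging} Let $\omega\in\{\pm1,\pm i\}$. On $\C\times\C$, choose a smooth probability density
$$\varpi(b,q)=\eta(b)\,\varpi_0(|q|)\,\big(1+\Re(\omega e(q))\big),$$
where $\varpi_0\ge0$ is supported in $(1,2)$. Let $\gamma(z)=b+qz$ be a random similarity, with $(b/\ell,q/\ell)$ distributed according to $\varpi$. We write $\langle\cdot\rangle$ for the average over $\gamma$.

The map $\Phi_\gamma:=\gamma\Phi\gamma^{-1}$ preserves Lebesgue measure and is the identity outside $B(0,5\ell)$. Moreover $k_{\Phi_\gamma}(x,y)=k_\Phi(\gamma^{-1}x,\gamma^{-1}y)$. Set
$$\bar k:=\langle k_{\Phi_\gamma}\rangle,\qquad \bar k^\flat(x,y):=\langle k^\flat(\gamma^{-1}x,\gamma^{-1}y)\rangle,\qquad W(x):=\langle\1_{|x-b|<|q|}\rangle .$$
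The function $W$ is nonnegative, does not depend on $\omega$, is supported in $B(0,3\ell)$, and has integral comparable to $\ell^2$. The argument of $q$ is independent of $(b,|q|)$, and $\langle\Re e(z/q)\rangle=\frac12\Re(\omega e(z))$. Therefore
\begin{equation}\label{kbar}
\bar k(x,y)=\frac t2\,W(x)\,\Re\big(\omega e(x-y)\big)+\bar k^\flat(x,y).
\end{equation}

\step3{Nearby pairs} Let $z:=x-y$, with $0<|z|\le40\ell$. The kernel $\bar k^\flat$ then vanishes unless $|x|\le45\ell$. In the integral over $(b,q)$, take $x'=(x-b)/q$ and $z'=z/q$ as new variables. We get
$$\bar k^\flat(x,x-z)=\iint k^\flat(x',x'-z')\,\tilde\varpi\Big(\frac x\ell-\frac{zx'}{\ell z'},\frac z{\ell z'}\Big)\frac{dx'\,dz'}{|z'|^2},\qquad\tilde\varpi(b,q):=|q|^4\varpi(b,q).$$
On the support of the integrand, $|x'|\le46$ and $|z|/2\ell\le|z'|\le|z|/\ell$. Derivatives in $x$ and $z$ fall on $\tilde\varpi$ only, and each costs a factor $O(1/|z|)$. By \eqref{flat}, for $|\alpha|\le9$,
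$$|\partial^\alpha\bar k^\flat|\lesssim\Big(t^2+\frac{|z|}\ell\log\frac{200\ell}{|z|}\Big)|z|^{-|\alpha|}\lesssim\frac{\log2\ell}\ell\,(1+|z|)\,|z|^{-|\alpha|}.$$
Lemma \ref{bil}(b) now gives
\begin{equation}\label{near}
\big\|[\bar k^\flat\,\chi(|x-y|/\ell)]\big\|_p\lesssim p^2\ell\log2\ell .
\end{equation}

\step4{Distant pairs} If $|x-y|\ge20\ell$, at most one of the two points is moved. Thus $\bar k\,(1-\chi(|x-y|/\ell))=k_2(x,y)+k_2(y,x)$, where
$$k_2(x,y):=\big(1-\chi(|x-y|/\ell)\big)\big\langle\g(\Phi_\gamma x-y)-\g(x-y)\big\rangle .$$
This kernel is supported in $\{|x|\le5\ell,\ |y|\ge15\ell\}$. Write $\Phi_\gamma x=x+q(\Phi x'-x')$ and use $x'$ as a variable in place of $b$. A derivative in $x$ then falls on a smooth factor, and we find
$$|\partial_x^\alpha\partial_y^{\alpha'}k_2|\lesssim\ell^{1-|\alpha|}|y|^{-1-|\alpha'|}.$$
By Lemma \ref{bil}(a),
\begin{equation}\label{far}
\|[k_2]\|_p\lesssim p^2\ell .
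\end{equation}

\step5{The bound for $W$} Let $Y:=\langle H\circ\Phi_\gamma-H\rangle$. By \eqref{expone} and Jensen's inequality, $\E e^{-\beta Y}\le1$. So the negative part of $Y$ has $L^p$ norm $O(p)$. On the other hand, Lemma \ref{maps} and \eqref{kbar}--\eqref{far} give
$$\Big\|Y-\frac t4\,\Re\big(\omega\Ani_\ell(W)\big)\Big\|_p\lesssim p^2\ell\log2\ell+p\ell^5/L\lesssim p^2\ell\log2\ell,$$
because $\ell^4=R\lesssim L$. This bounds the negative part of $\Re(\omega\Ani_\ell(W))$. Using the four values of $\omega$, we obtain
\begin{equation}\label{aniW}
\|\Ani_\ell(W)\|_p\lesssim p^2\ell^{3/2}\log2\ell .
\end{equation}

\step6{General weights} Let $\tilde w:=w*W/\int W$. It is a superposition of translates of $W$ centered in $LK$, with total weight $O(R^2/\ell^2)$. By \eqref{aniW},
$$\|\Ani_\ell(\tilde w)\|_p\lesssim p^2R^2\ell^{-1/2}\log2\ell .$$
Next, $|\partial^\alpha(w-\tilde w)|\lesssim\ell R^{-1-|\alpha|}$ for $|\alpha|\le9$, and $\chi(\cdot/R)-\chi(\cdot/\ell)$ vanishes on $[0,\ell]$. Hence Lemma \ref{bil}(b) yields
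$$\|\Ani_\ell(w-\tilde w)\|_p\lesssim p^2R\ell,\qquad\|\Ani_R(w)-\Ani_\ell(w)\|_p\lesssim p^2R^2/\ell .$$
The sum of the three bounds is $O(p^2R^{2-1/8}\log2R)$.
\end{proof}

\section{The drift of linear statistics}\label{s4}
Let $\vartheta$ be a smooth cutoff, supported in $\B$ and equal to $1$ near $LK$. Define the mobility $\mob:=\vartheta^2/(2\pi\mu)$. On configurations of distinct points, consider the operator
\begin{equation}\label{gen}
\LL F:=\sum_i\Big(\frac1\beta\,\mathrm{div}_i\big(\mob(x_i)\nabla_iF\big)-\mob(x_i)\nabla_iH\cdot\nabla_iF\Big).
\end{equation}
It is symmetric with respect to the Gibbs measure, on smooth functions with compact support.

\begin{prop}\label{drift}
Let $\xi$ be a bump of scale $R$ supported in $B(x_0,R)\cap LK$, and let $F:=f(\xi)$. Then
$$\LL F=-\big(F-\Mean(\xi)\big)+\mathcal E_\xi,\qquad\|\mathcal E_\xi\|_p\lesssim p^2R^{-1/10}.$$
\end{prop}
\begin{proof}
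\step1{An exact identity} Let $\psi:=\nabla\xi/(2\pi\mu)$, which we also view as a complex-valued function. It satisfies $|\partial^\alpha\psi|\lesssim R^{-1-|\alpha|}$ for $|\alpha|\le11$. By \eqref{H},
$$\sum_i\psi(x_i)\cdot\nabla_iH=\iint_{x\ne y}\psi(x)\cdot\nabla\g(x-y)\,X(dx)f(dy).$$
Write $X=\mu+f$. Since $-\Delta\g=2\pi\delta_0$, we have $\int\mu(x)\psi(x)\cdot\nabla\g(x-y)\,dx=\xi(y)$, so the part in $\mu$ equals $F$. We symmetrize the part in $f$, and use that $v\cdot\nabla\g(z)=-\Re(v/z)$. This gives
\begin{equation}\label{loop}
\LL F=-F+\frac1\beta\int\dv\psi\,dX+\frac12\,\Re\Big[\frac{\psi(x)-\psi(y)}{x-y}\Big].
\end{equation}

\step2{The bilinear term} Write $\chi_R:=\chi(|x-y|/R)$. The part of the bracket in \eqref{loop} that carries the factor $1-\chi_R$ equals $2[\psi(x)(1-\chi_R)/(x-y)]$. By the second case of Lemma \ref{bil}(a), its $L^p$ norm is $O(p^2/R)$.

For $|x-y|\le40R$, Taylor's formula gives
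$$\frac{\psi(x)-\psi(y)}{x-y}=\partial\psi(x)+\bar\partial\psi(x)\,e(x-y)+k_3(x,y),\qquad|\partial^\alpha k_3|\lesssim R^{-3}|x-y|^{1-|\alpha|}.$$
Here $\partial$ and $\bar\partial$ applied to $\psi$ are the Wirtinger derivatives. Lemma \ref{bil}(b) shows that $\|[k_3\chi_R]\|_p\lesssim p^2/R$. Proposition \ref{ani}, applied to $R^2\bar\partial\psi$, shows that $\|\Ani_R(\bar\partial\psi)\|_p\lesssim p^2R^{-1/10}$. Finally, restoring the diagonal,
$$[\partial\psi(x)\chi_R]=\iint\partial\psi(x)\chi_R\,df\,df-\int\partial\psi\,dX ,$$
and the double integral has norm $O(p^2/R^2)$ by Lemma \ref{bil}(a).

\step3{The mean} Since $\Re\partial\psi=\frac12\dv\psi$, we have shown that, up to an error of norm $O(p^2R^{-1/10})$,
$$\LL F=-F+\Big(\frac1\beta-\frac14\Big)\int\dv\psi\,dX .$$
By Lemma \ref{lin}(a), replacing $X$ by $\mu$ here costs $O(p/R^2)$. It remains to note that
$$\int\mu\,\dv\psi=-\frac1{2\pi}\int\nabla\xi\cdot\nabla\log\mu=\frac1{2\pi}\int\xi\,\Delta\log\mu.\qedhere$$
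\end{proof}

\section{Construction of the coupling and conclusion}\label{s5}
\subsection{The dynamics}
The diffusion with generator \eqref{gen} is
\begin{equation}\label{sde}
dx_i=\Big(\frac1\beta\nabla\mob(x_i)-\mob(x_i)\nabla_iH\Big)d\tau+\sqrt{2\mob(x_i)/\beta}\;dB_i,
\end{equation}
where the $B_i$ are independent planar Brownian motions. The case of constant mobility is studied in \cite{BCF}.

\begin{lem}\label{dyn}
Equation \eqref{sde} has a global solution without collisions, and the Gibbs measure is stationary for it.
\end{lem}
\begin{proof}
The function $\sqrt\mob$ is smooth, so the coefficients are locally Lipschitz away from collisions. Points that start in $\{\mob=0\}$ do not move, and the others stay in a fixed bounded set. On the support of $\mob$ we have $\Delta_iH=2\pi\mu(x_i)$ and $|\nabla\mob|^2\le C\mob$. Hence
$$\LL H=\sum_i\Big(\frac1\beta\big(\mob\,\Delta_iH+\nabla\mob\cdot\nabla_iH\big)-\mob|\nabla_iH|^2\Big)\le CN .$$
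The energy $H$ is bounded below on bounded sets and tends to $+\infty$ at collisions. It is therefore a Lyapunov function, and no collision occurs. Finally, $\E\,\LL F=0$ for every smooth $F$ with compact support in the set of distinct points. Stationarity follows from Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK} and uniqueness of solutions.
\end{proof}

\subsection{Allocating the background}
\begin{lem}\label{alloc}
There are probability densities $\pi_1,\dots,\pi_N$, depending measurably on the configuration, such that $\sum_i\pi_i=\mu$ and the following holds. If $v$ is supported in $B(x_0,R)$, with $1\le R\le\ep_0L$, $|v|\le R^{-1}$ and $|\nabla v|\le R^{-2}$, then
$$\mathcal Q(v):=\sum_i\int|v(x_i)-v(y)|^2\pi_i(y)\,dy\qquad\text{satisfies}\qquad\|\mathcal Q(v)\|_p\lesssim p/R .$$
\end{lem}
\begin{proof}
We build a transport plan from $X$ to $\mu$ in stages $j=0,1,\dots$, as long as $2^j\le\ep_0L$. At stage $j$, consider a dyadic square $Q$ of side $2^j$, and the parts of $X$ and $\mu$ in $Q$ that are still unmatched. Let $m$ be the smaller of their two masses. Take from each of them the multiple that has mass $m$, and match these two multiples by the product coupling. After the last stage, match what is left by the product coupling. The resulting plan has the form $\sum_i\delta_{x_i}\otimes\pi_i$.

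Up to stage $j$, equal masses have been removed from $X$ and $\mu$ in $Q$. So the mass left unmatched in $Q$ after that stage is exactly $|f(Q)|$.

Let $2^{j_0}\le R<2^{j_0+1}$. Stage $0$ contributes $O(R^2\cdot R^{-4})$ to $\mathcal Q(v)$. At a stage $1\le j\le j_0$, there are $O(R^24^{-j})$ squares that meet the support of $v$. In each of them the matched mass is at most $\sum|f(Q')|$, where the sum is over the four children $Q'$, and the oscillation of $v$ is $O(2^j/R^2)$. By Lemma \ref{lin}(c), the contribution of this stage has norm
$$O\big(R^24^{-j}\cdot p2^j\cdot4^jR^{-4}\big)=O(p2^j/R^2).$$
For the mass matched after stage $j_0$, we use $|v(x)-v(y)|^2\le2|v(x)|^2+2|v(y)|^2$. Its contribution is at most $2R^{-2}\sum|f(Q)|$, where the sum is over the $O(1)$ squares of side $2^{j_0}$ that meet the support of $v$. This has norm $O(p/R)$. Summing over the stages proves the lemma.
\end{proof}

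\subsection{Conclusion: proof of Theorem \ref{th1}}
Run the stationary solution of \eqref{sde} up to time $T:=\log N$. The configuration of the theorem is the one at time $T$.

\step1{The white noise} Let $D:=\{(y,u)\in\R^2\times\R:0<u\le\mu(y)\}$. At each time, $D$ is partitioned into the cells
$$C_i:=\Big\{(y,u):\sum_{j<i}\pi_j(y)<u\le\sum_{j\le i}\pi_j(y)\Big\},$$
which have volume $1$. Let $\Pi_\tau$ be the orthogonal projection of $L^2(D;\R^2)$ onto the functions that are constant on each cell at time $\tau$. Let $\W'$ be a cylindrical Brownian motion on $L^2(D;\R^2)$, independent of the dynamics. For $\phi$ in this space, define
$$d\W_\tau(\phi):=\sum_i\Big(\int_{C_i}\phi\Big)\cdot dB_i+\big(\phi-\Pi_\tau\phi,\,d\W'_\tau\big).$$
This martingale is linear in $\phi$. Its quadratic variation has rate $\|\Pi_\tau\phi\|^2+\|\phi-\Pi_\tau\phi\|^2=\|\phi\|^2$. By L\'evy's theorem, $\W$ is a cylindrical Brownian motion.

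\step2{The free field} For $\xi\in H^1$ supported in $LK$, let $v_\xi:=\nabla\xi/\sqrt{\pi\beta\mu}$, seen as a function of $(y,u)\in D$ that does not depend on $u$. Then $\|v_\xi\|^2_{L^2(D)}=2\Var(\xi)$. Let $G'$ be a GFF independent of everything else, and set
$$G(\xi):=e^{-T}G'(\xi)+\int_0^Te^{\tau-T}\,d\W_\tau(v_\xi).$$
This process is centered, Gaussian and linear in $\xi$, and $\E\,G(\xi)^2=\Var(\xi)$. So $G$ is a GFF.

\step3{The error} Let $\xi$ be a bump of scale $R=\ell\sqrt N$. Using a partition of unity with a bounded number of terms, and changing $R$ and $\xi$ by bounded factors, we may assume that $1\le R\le\ep_0L$ and that the disc is centered in $LK$. Let $F_\tau$ be the value of $f(\xi)$ at time $\tau$. By It\^o's formula and Proposition \ref{drift},
$$dF_\tau=-\big(F_\tau-\Mean(\xi)\big)d\tau+\mathcal E_\xi\,d\tau+\sum_iv_\xi(x_i)\cdot dB_i .$$
Solving this linear equation and subtracting $G(\xi)$, we get
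\begin{equation}\label{duh}
\Err_N(\xi)=e^{-T}\big(F_0-\Mean(\xi)-G'(\xi)\big)+\int_0^Te^{\tau-T}\mathcal E_\xi\,d\tau+\int_0^Te^{\tau-T}\,dM_\tau,
\end{equation}
where $dM_\tau:=\sum_iv_\xi(x_i)\cdot dB_i-d\W_\tau(v_\xi)$. The quadratic variation of $M$ has rate
$$\sum_i\Big|v_\xi(x_i)-\int_{C_i}v_\xi\Big|^2+\|v_\xi-\Pi_\tau v_\xi\|^2=\sum_i\int_{C_i}|v_\xi(x_i)-v_\xi|^2=\mathcal Q(v_\xi).$$

It suffices to treat $p\ge2$. The first term of \eqref{duh} has norm $O(p/N)$. By stationarity and Minkowski's inequality, the second has norm at most $\|\mathcal E_\xi\|_p\lesssim p^2R^{-1/10}$. For the third we use the Burkholder--Davis--Gundy inequality, whose constant is $O(\sqrt p)$ for continuous martingales. With stationarity and Lemma \ref{alloc}, it gives the bound
$$C\sqrt p\,\|\mathcal Q(v_\xi)\|_{p/2}^{1/2}\lesssim pR^{-1/2}.$$
This proves \eqref{main}. \qed

\section{Proofs of the additional results}\label{s6}
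We return to the original variables, except in Section \ref{s62}.

\subsection{The potential: proof of Corollary \ref{pot}}
Let $r\le r'\le2r$. By Newton's theorem and scaling, $\g*\eta_r-\g*\eta_{r'}$ is a bounded multiple of a bump of scale $r'$. Let $u(x):=\Err_N(\xi_{x,\ell})$, which has a smooth version. Summing \eqref{main} over the dyadic scales between $\ell$ and $\ell_0$ gives
\begin{equation}\label{ubound}
\|u(x)\|_p+\ell\|\nabla u(x)\|_p\lesssim p^2(\ell\sqrt N)^{-1/10}.
\end{equation}
Cover $K'$ by $O(\ell^{-2})$ discs of radius $\ell$, and apply Morrey's inequality in each. For $p\ge3$, its constant can be taken independent of $p$. We find
$$\Big\|\sup_{K'}|u|\Big\|_p\lesssim\ell^{-2/p}p^2(\ell\sqrt N)^{-1/10},$$
and the choice $p=\log N$ gives \eqref{pot2}.

For \eqref{pot1}, take $\ell=N^{-1/2}$ in \eqref{ubound}, and note that $\Mean(\xi_{x,\ell})=O(1)$. Let $n$ be the number of points in $B(x,\ell)$, and let $Z:=\max_i\log_+(\ell/|x_i-x|)$. Then
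$$|h_{N,0}(x)-h_{N,\ell}(x)|\lesssim1+n(1+Z).$$
By Lemma \ref{lin}(a) and (d), both $n$ and $Z$ have $L^p$ norms $O(p)$. \qed

\subsection{Decay of density correlations}\label{s62}
In this subsection we use blown-up variables.

\begin{prop}\label{decay}
Let $A\ge1$ and $\delta>0$. There is $\Lambda$ such that the following holds for $N$ large. If $\varphi$ is supported in $B(0,A)$, $|\varphi|\le1$, and $F_x:=f(\varphi(\cdot-x))$, then
$$|\E\,F_xF_{x'}|\le\delta\qquad\text{for all }x,x'\in LK\text{ with }|x-x'|\ge\Lambda .$$
\end{prop}
\begin{proof}
Take $x$ as the origin. Fix $M\ge A$ and a vector $u$ with $|u|\le M$. Let $n$ be a large integer, and set $\ep:=1/n$ and $r_j:=2M4^j$. In Steps 1 to 3 the constants may depend on $M$, but not on $n$.

\step1{A localized translation} Let $\psi_0$ be a smooth divergence-free vector field, equal to $u$ on $B(0,1)$ and supported in $B(0,2)$, with derivatives bounded in terms of $M$. Let $T_j^\pm$ be the flow of $\psi_0(\cdot/r_j)$ at time $\pm\ep$, and let
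$$\Phi_\pm:=T_n^\pm\circ\dots\circ T_1^\pm .$$
These maps preserve Lebesgue measure. They are the translations by $\pm u$ on $B(0,r_0)$, and the identity outside $B(0,2r_n)$. For $2r_{j-1}\le|z|\le2r_j$ we have $\Phi_\pm z=T_j^\pm z\pm(n-j)\ep u$. Hence
$$\Phi_\pm=\mathrm{Id}\pm\psi+w_\pm,\qquad\psi:=\ep\sum_{j=1}^n\psi_0(\cdot/r_j),$$
with
$$|\partial^\alpha\psi(z)|\lesssim\ep(r_0+|z|)^{-|\alpha|}\quad(|\alpha|\ge1),\qquad|\partial^\alpha w_\pm(z)|\lesssim\ep^2(r_0+|z|)^{-1-|\alpha|}\quad(|\alpha|\ge0).$$

\step2{Its cost} Let $Q$ and $S_\pm$ be the complex difference quotients of $\psi$ and $w_\pm$, for example $Q(z,y)=(\psi(z)-\psi(y))/(z-y)$. Then
$$k:=k_{\Phi_+}+k_{\Phi_-}=-\Re\log\big((1+Q+S_+)(1-Q+S_-)\big)$$
has no term linear in $Q$ alone. Let $(\vartheta_j)_{j\ge0}$ be a smooth dyadic partition of unity. The function $\vartheta_j$ is supported where $D_j/2\le|z|\le2D_j$, with $D_j:=2^jr_0$, except that $\vartheta_0$ is supported in $B(0,2r_0)$.

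Consider first the kernel $\vartheta_j(z)\sum_{|j'-j|\le2}\vartheta_{j'}(y)\,k(z,y)$. On its support, $|Q|\lesssim\ep/D_j$ and $|S_\pm|\lesssim\ep^2/D_j^2$, and each derivative costs at most $C/|z-y|$. By Lemma \ref{bil}(b) it contributes $O(\ep^2)$ to $\E|[k]|$. It vanishes for all but $O(n)$ values of $j$.

Consider next $\vartheta_j(z)\sum_{j'\ge j+3}\vartheta_{j'}(y)\,k(z,y)$. On its support,
$$|Q|\lesssim\ep\,\frac{\log(|y|/D_j)}{|y|},\qquad|S_\pm|\lesssim\frac{\ep^2}{D_j|y|}.$$
So the kernel is $O(\ep^2/(D_j|y|))$. A derivative in $z$ costs $C/D_j$ in this bound, and a derivative in $y$ costs $C/|y|$. By Lemma \ref{bil}(a) the contribution is $O(\ep^2/D_j)$. Since $k$ is symmetric, we conclude that $\E|[k]|\lesssim\ep$.

\step3{Approximate invariance} The relative entropy of the image of the Gibbs measure under $\Phi_\pm$, with respect to the Gibbs measure, is $\beta\,\E(H\circ\Phi_\pm-H)$. Both entropies are nonnegative. By Lemma \ref{maps} and Step 2, their sum is $O(\ep+r_n^5/L)$. By Pinsker's inequality, $\Phi_+$ moves the Gibbs measure by $O(\sqrt\ep)$ in total variation, once $N$ is large.

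If $|x'|\ge2r_n+A$, then $F_{x'}\circ\Phi_+=F_{x'}$ and $F_0\circ\Phi_+=F_{-u}+O(1/L)$. All these variables have bounded fourth moments, by Lemma \ref{lin}(a). Hence, for $N$ large,
\begin{equation}\label{shift}
|\E\,F_0F_{x'}-\E\,F_{-u}F_{x'}|\le C_M\,\ep^{1/4}.
\end{equation}

\step4{Averaging} Integrate \eqref{shift} against $\eta_M(u)\,du$. The average of $F_{-u}$ is $f(\varphi*\eta_M)$. The function $\varphi*\eta_M$ is $O(A^2/M^2)$ times a bump of scale $2M$. By Lemma \ref{lin}(a),
$$|\E\,F_0F_{x'}|\le C_AM^{-2}+C_M\ep^{1/4}.$$
Choose $M$ large, then $n$ large, and let $\Lambda:=2r_n+A$.
\end{proof}

\subsection{Two derivatives in \texorpdfstring{$L^1$}{L1}: proof of Theorem \ref{th2}}
Here the constants may depend on $\xi$. Let $\rho:=3\eta-3\eta_2+\eta_3$ and $\rho_j:=4^j\rho(2^j\cdot)$. Then
$$\xi*\rho_j-\xi=\int\Delta^3_{2^{-j}h}\xi\;\eta(h)\,dh ,$$
so \eqref{besov} gives $\|\xi*\rho_j-\xi\|_{L^1}\lesssim4^{-j}$. Set $\xi_j:=\xi*\rho_j*\rho_j$, for $j\ge j_0$, where $j_0$ is so large that all the supports below lie in $K$. We have
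\begin{equation}\label{atoms}
\xi_{j+1}-\xi_j=\int\varphi_j(\cdot-x)\,\nu_j(x)\,dx,\qquad\varphi_j:=4^{-j}(\rho_j+\rho_{j+1}),\quad\nu_j:=4^j\,\xi*(\rho_{j+1}-\rho_j).
\end{equation}
Each $\varphi_j$ is a bounded multiple of a bump of scale $3\cdot2^{-j}$, and $\|\nu_j\|_{L^1}\lesssim1$. Since $\xi\in H^1$, Plancherel's formula and dominated convergence give $2^{-j}\|\nu_j\|_{L^2}\to0$. Let $2^J\le\sqrt N<2^{J+1}$, and fix an integer $M$.

\step1{Large scales} By \eqref{atoms} and Theorem \ref{th1},
$$\E|\Err_N(\xi_{J-M})|\lesssim N^{-1/20}+\sum_{j<J-M}2^{(j-J)/10}\lesssim N^{-1/20}+2^{-M/10}.$$
Moreover $\xi_{J-M}\to\xi$ in $H^1$ as $N\to\infty$. So $\Mean(\xi-\xi_{J-M})\to0$, and $G(\xi-\xi_{J-M})\to0$ in $L^2$.

\step2{Scales near the interparticle distance} Let $|j-J|\le M$ and $F_x:=\Fluct_N(\varphi_j(\cdot-x))$. Then
$$\E\,\Fluct_N(\xi_{j+1}-\xi_j)^2=\iint\E(F_xF_{x'})\,\nu_j(x)\nu_j(x')\,dx\,dx' .$$
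Given $\delta>0$, Proposition \ref{decay} provides $\Lambda$ such that the pairs with $|x-x'|\ge\Lambda/\sqrt N$ contribute $O(\delta)$. For the other pairs we use $|\E F_xF_{x'}|\le C_M$ and
$$\int_{B(x,\Lambda/\sqrt N)}|\nu_j|\le\sqrt\pi\,\Lambda N^{-1/2}\|\nu_j\|_{L^2}\lesssim\Lambda2^M2^{-j}\|\nu_j\|_{L^2}\longrightarrow0 .$$
As $\delta$ is arbitrary, $\Fluct_N(\xi_{J+M}-\xi_{J-M})\to0$ in $L^2$.

\step3{Smaller scales} By Lemma \ref{lin}(d),
$$\E|\Fluct_N(\xi-\xi_{J+M})|\lesssim N\|\xi-\xi_{J+M}\|_{L^1}\lesssim4^{-M}.$$
Together, the three steps give $\limsup_N\E|\Err_N(\xi)|\lesssim2^{-M/10}$. We let $M\to\infty$. \qed

\subsection{Finite Dirichlet energy: proof of Theorem \ref{th3}}
Let $\vartheta$ be a smooth cutoff supported in $K$, equal to $1$ near all the sets $\gamma(\supp\xi)$ with $\gamma\in\mathcal S$. The constants may depend on $\vartheta$ and $\mathcal S$. The map $\mathcal D:\varphi\mapsto\Err_N(\vartheta\varphi)$ is a compactly supported distribution with values in the Hilbert space of square integrable random variables. Set
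$$m(\omega):=\E|\mathcal D(e^{i\omega\cdot})|^2,\qquad\kappa_N(\lambda):=\min(1,\lambda/\sqrt N)^{1/5}.$$
For $\lambda\ge1$, the function $\vartheta\,\eta_{1/\lambda}(\cdot-x)$ is $O(\lambda^2)$ times a bump of scale $1/\lambda$. We claim that
$$\E|\mathcal D(\eta_{1/\lambda}(\cdot-x))|^2\lesssim\lambda^4\kappa_N(\lambda).$$
For $\lambda\le\sqrt N$ this is Theorem \ref{th1}. For $\lambda>\sqrt N$, bound each of the three terms of $\Err_N$ separately, using the counting bound of Lemma \ref{lin}(a). Integrate the claim in $x$, which ranges over a bounded set. Since $|\hat\eta|\ge\cos1$ on the unit disc, Plancherel's formula gives
\begin{equation}\label{mbound}
\int_{|\omega|\le\lambda}m(\omega)\,d\omega\lesssim\lambda^4\kappa_N(\lambda).
\end{equation}

Suppose first that $\xi$ is smooth. By Plancherel's formula in $b$,
$$\int_\C\E|\mathcal D(\xi\circ\gamma^{-1})|^2\,db=\frac{|q|^4}{(2\pi)^2}\int m(\omega)\,|\hat\xi(\bar q\omega)|^2\,d\omega .$$
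Integrate in $q$ over an annulus $c^{-1}\le|q|\le c$ that contains the dilation factors of $\mathcal S$. For $|\omega|\ge1$,
$$\int_{c^{-1}\le|q|\le c}|\hat\xi(\bar q\omega)|^2\,dq=|\omega|^{-2}\int_{|\omega|/c\le|\omega'|\le c|\omega|}|\hat\xi(\omega')|^2\,d\omega' .$$
For $|\omega|\le1$ we use $|\hat\xi|\le\|\xi\|_{L^1}$. Applying \eqref{mbound} on each dyadic annulus, we obtain
$$\int_{\mathcal S}\E|\Err_N(\xi\circ\gamma^{-1})|^2\,db\,dq\lesssim\kappa_N(1)\|\xi\|_{L^1}^2+\int|\omega|^2|\hat\xi(\omega)|^2\kappa_N(|\omega|)\,d\omega .$$
For fixed $N$, the map $\xi\mapsto\Err_N(\xi)$ is continuous from $H^1$ to $L^1$, by Lemma \ref{lin}(d). So the inequality extends to $\xi\in H^1$, by mollification and Fatou's lemma. Its right-hand side tends to $0$ by dominated convergence. \qed

\subsection{Zero temperature: proof of Proposition \ref{zero}}
Fix a nonzero smooth function $\vartheta\ge0$ supported in $K$, and let $r:=\ep N^{-1/2}$. Let $u_N$ be the convolution of $\eta_r$ with the indicator of the set of points at distance more than $2r$ from the configuration. Then $0\le u_N\le1$, and $u_N$ vanishes at every particle. It equals $1$ outside a set of area at most $9\pi\ep^2$. For $\ep$ small and fixed, it follows that $\Fluct_N(\vartheta u_N)\le-cN$, whereas $\|\vartheta u_N\|_{C^s}\le CN^{s/2}$. The norms of the linear forms $\Fluct_N$ on the Banach space of $C^s$ functions supported in $K$ thus tend to infinity. The Banach--Steinhaus theorem concludes the proof. \qed

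\begin{thebibliography}{BBNY19}
\bibitem[AHM15]{AHM} Y. Ameur, H. Hedenmalm, N. Makarov, Random normal matrices and Ward identities, \emph{Ann. Probab.} 43 (2015).
\bibitem[AKT84]{AKT} M. Ajtai, J. Koml\'os, G. Tusn\'ady, On optimal matchings, \emph{Combinatorica} 4 (1984).
\bibitem[AS21]{AS} S. Armstrong, S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, \emph{Ann. Probab.} 49 (2021).
\bibitem[BBNY19]{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, \emph{Adv. Theor. Math. Phys.} 23 (2019).
\bibitem[BCF18]{BCF} F. Bolley, D. Chafa\"i, J. Fontbona, Dynamics of a planar Coulomb gas, \emph{Ann. Appl. Probab.} 28 (2018).
\bibitem[BL26]{BL} J. Boursier, T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
\bibitem[CGX26]{CGX} D. Chafa\"i, D. Garc\'ia-Zelada, Y. Y. Xu, Singular central limit theorems for the spherical ensemble and beyond, arXiv:2606.00330.
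\bibitem[EK86]{EK} S. N. Ethier, T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem[FP81]{FP} J. Fr\"ohlich, C. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, \emph{Comm. Math. Phys.} 81 (1981).
\bibitem[GS95]{GS} G. M. Graf, D. Schenker, On the molecular limit of Coulomb gases, \emph{Comm. Math. Phys.} 174 (1995).
\bibitem[KMT75]{KMT} J. Koml\'os, P. Major, G. Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF. I, \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975).
\bibitem[Leb21]{Leb} T. Lebl\'e, The two-dimensional one-component plasma is hyperuniform, arXiv:2104.05109.
\bibitem[LLW19]{LLW} G. Lambert, M. Ledoux, C. Webb, Quantitative normal approximation of linear statistics of $\beta$-ensembles, \emph{Ann. Probab.} 47 (2019).
\bibitem[LLZ24]{LLZ} G. Lambert, T. Lebl\'e, O. Zeitouni, Law of large numbers for the maximum of the two-dimensional Coulomb gas potential, \emph{Electron. J. Probab.} 29 (2024).
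\bibitem[LP23]{LP} G. Lambert, E. Paquette, Strong approximation of Gaussian $\beta$ ensemble characteristic polynomials: the hyperbolic regime, \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem[LS18]{LS} T. Lebl\'e, S. Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} 28 (2018), 443--508.
\bibitem[NH79]{NH} D. R. Nelson, B. I. Halperin, Dislocation-mediated melting in two dimensions, \emph{Phys. Rev. B} 19 (1979).
\bibitem[RV07a]{RV1} B. Rider, B. Vir\'ag, The noise in the circular law and the Gaussian free field, \emph{Int. Math. Res. Not.} (2007).
\bibitem[RV07b]{RV2} B. Rider, B. Vir\'ag, Complex determinantal processes and $H^1$ noise, \emph{Electron. J. Probab.} 12 (2007).
\bibitem[SBK10]{SBK} F. Sausset, G. Biroli, J. Kurchan, Do solids flow?, \emph{J. Stat. Phys.} 140 (2010).
\bibitem[Ser23]{Ser} S. Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023), 1074--1142; arXiv:2003.11704.
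\bibitem[Tho24]{Tho} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, \emph{Comm. Pure Appl. Math.} 77 (2024).
\end{thebibliography}
\end{document}
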